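\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{The}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}[Lem]{Corollary}
\newtheorem{Pro}[Lem]{Proposition}
\newtheorem{Defi}{Definition}
\def\Q{\mathbf Q}\def\R{\mathbf R}\def\Z{\mathbf Z}
\def\m{\mathfrak m}\def\p{\mathfrak p}\def\q{\mathfrak q}
\def\n{\mathfrak n}\def\ga{\mathfrak a}
\def\ord{\mathop{\rm ord}}\def\dlog{\mathop{\rm dlog}}
\def\Spec{\mathop{\rm Spec}}
\def\pf{\noindent{\em Proof.} }
\def\fin{\hfill$\diamond$\medskip}

\title{Toric embedded resolutions\\ of excellent schemes of large residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{quote}
{\bf Abstract.} We build embedded resolutions in regular excellent schemes of any dimension $d$, of equal or mixed characteristic. We assume that the residue fields of positive characteristic have finite degree of imperfection, and that their characteristic exceeds an explicit function of $d$. The resolution is a composition of weighted blow-ups, which are toric morphisms in suitable local coordinates, followed by a resolution of the toric singularities of the ambient space. The coordinates and the weights are found by minimizing a norm subject to Newton polyhedra. We deduce Grothendieck's resolution conjecture for quasi-excellent schemes of large residue characteristic. This includes the reduced schemes of finite type over $\Z[1/n]$, for an integer $n$ depending only on their dimension.
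\end{quote}

\section*{Introduction}

A {\it resolution of singularities} of a reduced Noetherian scheme is a proper birational morphism from a regular scheme. Grothendieck showed that a scheme over which all integral schemes of finite type have resolutions is quasi-excellent, and he conjectured the converse (see \cite{EGA}, 7.9). In characteristic zero the conjecture was proved by Hironaka and Temkin (see \cite{Hi}, \cite{Te1} and \cite{Te2}). Without hypothesis on the characteristic it was proved by Lipman in dimension two and by Cossart and Piltant in dimension three (see \cite{Li} and \cite{CP}).

For varieties over a perfect field whose characteristic is large with respect to the dimension, Perry and Schreieder have recently sketched a proof of resolution which uses a tame finite morphism to projective space (see \cite{PS}). They also mention an anonymous formal proof in arbitrary positive characteristic, which we have not seen, and a proof over perfect fields is claimed in \cite{Ti}. We use none of these works. In mixed characteristic we know of no general result in the literature beyond dimension three.

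Gonz\'alez P\'erez resolves a quasi-ordinary hypersurface in two stages (see \cite{GP}). A sequence of toric morphisms, each defined by a Newton polyhedron in {\it good coordinates}, gives a partial embedded resolution. The toric singularities of the ambient space are resolved afterwards. His coordinates come from fractional power series, and the characteristic monomials measure the progress. For arbitrary singularities in characteristic zero, McQuillan and Abramovich, Temkin and W\l odarczyk give procedures of the same shape, with weighted blow-ups and coordinates of maximal contact (see \cite{MQ} and \cite{ATW}). Neither source of coordinates exists when the residue characteristic is positive. Curves on regular surfaces are treated by weighted blow-ups in \cite{AQS}.

In this paper we carry out the two stages for arbitrary singularities of large residue characteristic. Put
$$P(d):=2^{3^{d+4}}.$$
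A field $\kappa$ of characteristic $p$ is {\it $F$-finite} if its degree of imperfection $\log_p[\kappa:\kappa^p]$ is finite. Let $X$ be a regular excellent Noetherian scheme of dimension $\le d$, all of whose residue fields of positive characteristic are $F$-finite of characteristic $>P(d)$. We prove that {\it every divisor of $X$ acquires simple normal crossings, and every integral subscheme becomes regular, after a finite sequence of weighted blow-ups} (see Theorem \ref{main}). There is no condition on the multiplicities or on the ramification of $X$ over $\Z$. We deduce that {\it a reduced quasi-excellent scheme has a projective resolution, which is an isomorphism over its regular locus, if its positive residue characteristics are large with respect to its dimension and degrees of imperfection} (see Theorem \ref{qe}).

The procedure is the following. Among the monomial valuations $\nu$, in all systems of coordinates, such that $\nu(I)\ge1$, we take the one which minimizes $\theta_1u_1+\theta_2u_2+\cdots$. Here $u_1\ge u_2\ge\cdots$ are the weights of $\nu$, and the $\theta_i$ are fixed constants with $p\gg\theta_1\gg\theta_2\gg\cdots$. The lexicographic invariant of \cite{ATW} is the limit case in which the ratios $\theta_i/\theta_{i+1}$ are infinite. Finite ratios absorb the errors, of relative size $1/p$, which are caused by inseparability.

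The proof has two main steps. In characteristic $p$ we show that every divisorial valuation is bounded above by a monomial valuation of no greater norm (see Theorem \ref{dom}). This gives uniqueness and semicontinuity of the minimizer. In mixed characteristic the derivations and the Frobenius used in this step are missing. We get around this by a continuity argument, each step of which takes place in a graded ring of characteristic $p$ (see Theorem \ref{mixed}).

Several tools are borrowed. The choice of a center by minimizing a norm is modeled on \cite{Ke}. The lattice of differentials of a valuation is that of \cite{Te3}. The components of a function with respect to Frobenius are the generators of test ideals in \cite{BMS}. We present weighted blow-ups by torus actions as in \cite{Wl}, and we pass to quasi-excellent schemes by the localization argument of \cite{Te1}. Resolution in characteristic zero is used as a known result. We prove nothing in small residue characteristic, and our resolutions are not compositions of ordinary blow-ups with regular centers.

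\section{Newton polyhedra and good centers}

We introduce the invariant of the procedure. The integer $d\ge1$ is fixed.

\subsection{A reminder of monomial valuations}

Let $(R,\m,\kappa)$ be a regular local ring of dimension $m$. By {\it coordinates} we mean a regular system of parameters $x=(x_1,\dots,x_m)$. Any $f\ne0$ is a finite sum $\sum e_\alpha x^\alpha$, where the $e_\alpha$ are units and the $\alpha$ are pairwise incomparable. These {\it exponents} depend only on $f$ and $x$ (see \cite{CP}, Proposition 2.1).

For $u\in\R^m_{\ge0}$, the {\it center} $\nu=(x,u)$ is the valuation $\nu(f)=\min\langle u,\alpha\rangle$. It determines its {\it weights} $u_i$ up to order, and it is {\it rational} if they are. Its {\it support} is $\p=(x_i\,/\,u_i>0)$. For $\lambda>0$ the ideal $\ga_\lambda(\nu)=\{f\,/\,\nu(f)\ge\lambda\}$ is $\p$-primary and generated by monomials. The graded ring of $\nu$ is $G=(R/\p)[X_i\,/\,u_i>0]$. We denote by $X_i$ the initial form of $x_i$, also when $u_i=0$. The completion $\hat G$ of $G$ at the {\it vertex} $(X_1,\dots,X_m)$ carries the center $\nu_G=(X,u)$.

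\begin{Lem}\label{coord}
If $x'$ are coordinates with $\nu(x'_i)\ge u_i$ for all $i$, then $(x',u)=\nu$.
\end{Lem}
\pf Both centers have support $\p$. The $\p$-primary ideals $\ga_\lambda(x',u)\subset\ga_\lambda(\nu)$ have the same colength at $\p$. \fin

If $\nu$ is rational we choose an integer $\ell>0$ such that the $a_i=\ell u_i$ are {\it even} integers, and we put
\begin{equation}\label{rees}
B=R[t,X_1,\dots,X_m]\subset R[t^{\pm1}],\qquad x_i=t^{a_i}X_i .
\end{equation}
This ring is regular, and it is graded by $\deg X_i=a_i$ and $\deg t=-1$. We have $B_0=R$ and $B/tB=G$. If $I$ is an ideal with $\nu(I)\ge1$, its {\it transform} is $I'=t^{-\ell}IB$. The image $J$ of $I'$ in $G$ is the {\it initial ideal}. It is generated by the initial forms of the $f\in I$ with $\nu(f)=1$.

\subsection{Definition of good centers}

Put $\theta_i=1$ for $i>d+1$. Choose $\theta_{d+1},\dots,\theta_1$, linearly independent over $\Q$, with
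$$3000\,\theta_{i+1}^3\le\theta_i\le4096\,\theta_{i+1}^3 .$$
Then $\theta_1^2<P(d)$. For a finite sequence $u$ of non-negative numbers we put $N(u)=\sum\theta_iu_{(i)}$, where $u_{(1)}\ge u_{(2)}\ge\cdots$ is its decreasing rearrangement. This is the maximum of the sums obtained from all rearrangements, so $N$ is convex and strictly increasing. We write $N(\nu)=N(u)$ and $S_k=\theta_1+\dots+\theta_k$.

\begin{Defi}
Let $R$ be complete, $I\subset\m$ and $c\in[0,1]\cap\Q$. A center $\nu$ is {\rm $c$-admissible} if $\nu(I)\ge1$ and $\nu(\m)\ge c$. The infimum of $N$ on these centers is denoted by $\mu_c(I,R)$, and a center attaining it is {\rm $c$-optimal}. A $c$-admissible center $\nu$ is {\rm $c$-good} if, whenever $\nu=(x,u)$, the vector $u$ minimizes $N$ among the $u'$ such that $(x,u')$ is $c$-admissible.
\end{Defi}
We omit $c$ when it is zero. Optimal centers are good, and $\mu\le\mu_c\le\mu+cS_m$. For any $R$ we put $\mu(I,R)=\mu(I\hat R,\hat R)$, with $\mu=\infty$ for the unit ideal.

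\begin{Lem}\label{basic}
Let $R$ be complete of dimension $m\le d+1$.
\begin{enumerate}
\item For each $x$ the minimizing vector $u_x(c)$ is unique. It is a continuous piecewise affine function of $c$, with rational coefficients and values in $[c,1]^m$. For $c_1>0$ only finitely many functions $u_x|_{[c_1,1]}$ occur.
\item Let $(x^{(j)},u^{(j)})$ be admissible centers with $u^{(j)}\to u$ and $x_i^{(j)}\in\mathfrak b_i$, for fixed ideals $\mathfrak b_i$. Then there is an admissible center $(x,u)$ with $x_i\in\mathfrak b_i$.
\item There exist $c$-optimal centers.
\item The set of all numbers $\mu(I,R)$, for $\dim R\le d+1$, contains no infinite strictly increasing sequence.
\end{enumerate}
\end{Lem}
\pf 1. The conditions on $u$ are $u_i\ge c$ and $\langle u,\alpha\rangle\ge1$, for the exponents of generators of $I$. Cut this polyhedron by the hyperplanes $u_i=u_j$. On each piece $N$ is linear, and it is not constant on any edge, since edges have rational directions. The set of minimizers is thus finite and convex, hence a single vertex. The dependence on $c$ is that of any parametric linear program. Replacing $u_i$ by $\min(u_i,1)$ preserves the conditions. If $c\ge c_1$, only the exponents with $|\alpha|<1/c_1$ matter.

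2. The conditions $(x)=\m$, $x_i\in\mathfrak b_i$ and $I\subset\ga_1(x,u)$ express the solvability of a finite system of polynomial equations over $R$, in $x$ and auxiliary unknowns. For each $k$ we have $I\subset\ga_1(x^{(j)},u)+\m^k$ if $j$ is large, so the system has a solution modulo $\m^k$. By the strong approximation theorem for complete local rings (see \cite{PP}) it has a solution.

3. This follows from 1 if $c>0$, and from 2 if $c=0$.

4. The number $\mu$ is an increasing function of the monomial ideal spanned by the exponents of $I$ in optimal coordinates. In any infinite sequence of monomial ideals some term contains a later one (see \cite{Ma}). \fin

We say that $I$ has {\it rank $\ge k$} if $I=R$ or if $I$ contains $k$ elements of a system of coordinates. On a regular excellent scheme this is an open condition.

\begin{Lem}\label{rank}
If $m,k\le d+1$, then $I$ has rank $\ge k$ if and only if $\mu(I,R)\ge S_k$.
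\end{Lem}
\pf If $I$ contains $k$ coordinates, an admissible center has $k$ weights $\ge1$. Otherwise $I\subset(x_1,\dots,x_j)+\m^2$ with $j<k$. The center with $j$ weights $1$ and the other weights $\frac12$ is then admissible, and it has $N<S_{j+1}$. \fin

\begin{Lem}\label{graded}
A rational $c$-admissible center $\nu$ is $c$-good for $I$ if and only if $\nu_G$ is $c$-good for $J\hat G$.
\end{Lem}
\pf By convexity, $u$ is a minimizer if it is a local minimizer. Near $u$ only the exponents with $\langle u,\alpha\rangle=1$ matter, and these are exponents of initial forms. By Lemma \ref{coord}, the initial forms of the coordinates $x$ with $\nu=(x,u)$ are all the homogeneous coordinates of $G$ of degrees $u$. So the property depends only on $(G,J)$, and this pair is the same for $\nu$ and $\nu_G$. \fin

\begin{Defi}
A {\rm suitable ring} is an excellent regular local ring of dimension $\le d$ whose residue field is infinite and $F$-finite, of characteristic $p>P(d)$.
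\end{Defi}

\section{Good centers in characteristic $p$}

In this section all rings have characteristic $p>P(d)$ and are $F$-finite, i.e., finite over their subring of $p$-th powers. Suitable rings of characteristic $p$ have this property (see \cite{Ku}). The letter $q$ denotes a power of $p$.

\subsection{The weights of a divisorial valuation}

A regular local ring $O$ has a {\it $p$-basis} $z=(z_1,\dots,z_n)$, for instance coordinates followed by lifts of a $p$-basis of the residue field. This means that every $f\in O$ is uniquely written as
$$f=\sum_{0\le\gamma_i<q}z^\gamma f_\gamma^q .$$
We call the $f_\gamma$ the {\it components} of $f$. If $f\ne0$ and $q$ is large, one of them is a unit.

A homomorphism of regular local rings, not necessarily local, is {\it separable} if it maps a $p$-basis to part of a $p$-basis. It is then injective, since its kernel is stable under taking components. Localizations, completions, and flat local homomorphisms with geometrically regular closed fiber are separable.

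A $p$-basis $s$ of a valued field $(L,v)$ is {\it orthogonal} if $v(f)=\min v(s^\gamma f_\gamma^q)$ for all $f$ and $q$. It is enough to check this for $q=p$.

\begin{Lem}\label{cartier}
Let $s$ be an orthogonal $p$-basis of $L$ and let $z$ be any $p$-basis. Write $\bigwedge\dlog z_i=\Delta\bigwedge\dlog s_i$ and $\delta_z=v(\Delta)$. The components with respect to $z$ satisfy
$$v(z^\gamma f_\gamma^q)\ge v(f)-(q-1)\delta_z .$$
\end{Lem}
\pf The iterated Cartier operator maps $g\bigwedge\dlog z_i$ to $g_0\bigwedge\dlog z_i$, and it does not depend on the $p$-basis. Hence $f_\gamma\Delta$ is the $0$-component of $z^{-\gamma}f\Delta$ with respect to $s$. This gives $qv(f_\gamma\Delta)\ge v(z^{-\gamma}f\Delta)$. \fin

Let $K$ be the field of fractions of $O$. A valuation $v$ of $K$, non-negative on $O$, is {\it divisorial} if its group is a cyclic subgroup of $\Q$ and $z$ remains $p$-independent in the completion of $K$. We allow the trivial valuation. If $v$ is not trivial, a uniformizer and lifts of a $p$-basis of its residue field form an orthogonal $p$-basis $s$ of $K$.

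Let $V$ be the ring of $v$. The forms $\dlog f$, for $f\in K^*$, span the lattice $\Omega_v=\bigoplus V\dlog s_i$. It contains $\Lambda=V\,dO=\bigoplus V\,dz_i$. The {\it weights} $w_1\ge\dots\ge w_n\ge0$ of $v$ are the values of the elementary divisors of $\Omega_v/\Lambda$, and we put $N(v)=N(w)$. A rational center $(x,u)$ is divisorial, with weights $u$ followed by zeros. Indeed, $x$ followed by lifts of a $p$-basis of $\kappa$ is an orthogonal $p$-basis.

\begin{Lem}\label{resext}
\begin{enumerate}
\item The restriction $v$ of a divisorial valuation $v'$ along a separable homomorphism $O\to O'$ is divisorial, and $N(v)\le N(v')$.
\item A divisorial valuation of $O$ extends to a divisorial valuation of $\hat O$ with the same weights.
\end{enumerate}
\end{Lem}
\pf 1. The first assertion is clear. Since $\Lambda\otimes V'$ is a direct summand of $\Lambda'$, the module $(\Omega_v/\Lambda)\otimes V'$ embeds in $\Omega_{v'}/\Lambda'$. Hence $w_i\le w'_i$.

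2. We may assume that $v$ has a uniformizer $\pi$. The $V$-algebra $A=V\otimes_O\hat O$ is faithfully flat. Its relative Frobenius is an isomorphism, because $O$ and $\hat O$ have a common $p$-basis. Therefore $A/\pi A$ is reduced, and its localization at a minimal prime is a field $\kappa'$ which has a common $p$-basis with $V/\pi V$. The $\pi$-adic completion of the corresponding localization of $A$ is a discrete valuation ring $V'$, with uniformizer $\pi$ and residue field $\kappa'$. So $s$ is an orthogonal $p$-basis of its field of fractions, and $z$ is a $p$-basis of it. It follows as above that $\hat O\to V'$ is injective. The induced valuation is the required one. \fin

Suppose now that $O=R$ is complete. Let $z$ consist of coordinates $x_1,\dots,x_m$ followed by lifts of a p-basis of $\kappa$. These lifts lie in a unique coefficient field, so that $R=\kappa[[x]]$. If $x^\alpha$ appears in $f$, then $x^{\lfloor\alpha/q\rfloor}$ appears in a component $f_\gamma$ whose index begins with $\alpha-q\lfloor\alpha/q\rfloor$.

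Put $b_i=v(z_i)$ and order the coordinates so that $b_1\ge b_2\ge\cdots$. The inclusions $\Lambda\subset\bigoplus V\dlog z_i\subset\Omega_v$ give
$$b_i\le w_i,\qquad\delta_z=\sum(w_i-b_i).$$
We denote by $\delta(v)$ the minimum of $\delta_z$ over these $p$-bases. If $\delta_z=0$, Lemma \ref{cartier} for large $q$ shows that $v(f)\le\langle b,\alpha\rangle$ whenever $x^\alpha$ appears in $f$. Hence {\it $v$ is a center if $\delta(v)=0$}.

\begin{Lem}\label{hasse}
Suppose that $\delta=\delta_z>0$, and put $\sigma=\delta/(p-1)$ and $r_i=\min(w_1,b_i+\delta)+\sigma$. The Hasse derivatives of $\kappa[[x]]$ satisfy $v(D^{(\alpha)}f)\ge v(f)-\sum\alpha_ir_i$.
\end{Lem}
\pf It suffices to treat one variable $x_i$. Put $c=r_i-\sigma$. The quotients of $\Omega_v$ by $\Lambda$ and by $\bigoplus V\dlog z_j$ are killed by the elements of value $w_1$ and $\delta$ respectively. Since $\dlog f\in\Omega_v$ we get $v(\partial_if)\ge v(f)-c$. Thus $D^{(\beta)}$ lowers values by at most $\beta c$ if $\beta<p$.

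We have $D^{(q\beta)}f=\sum z^\gamma(D^{(\beta)}f_\gamma)^q$. By Lemma \ref{cartier} this operator lowers values by at most $q\beta c+q\delta$. Writing $l<q$ in base $p$, we find that $D^{(l)}$ lowers values by at most $lc+q\sigma$.

Suppose that the minimum of $v(D^{(l)}f)+lr_i$ is $v(f)-\varepsilon$ with $\varepsilon>0$, and let $l$ be the least index attaining it. Leibniz' rule gives $v(D^{(Ml)}f^M)+Mlr_i=Mv(f)-M\varepsilon$. Take $M$ maximal with $Ml<q$. Then $M\varepsilon\le(q-Ml)\sigma\le l\sigma$, which is absurd for large $q$. \fin

\subsection{Bounding a valuation by a center}

\begin{The}\label{dom}
Let $R$ be complete, of dimension $m\le d+1$, with infinite residue field. For every divisorial valuation $v$ there is a rational center $\nu$ such that $\nu\ge v$ on $R$ and
$$N(\nu)\le N(v)-\delta(v)/\theta_1 .$$
\end{The}
\pf We use induction on $m$, for all the sequences $(\theta_j,\theta_{j+1},\dots)$ with $j+m\le d+2$, and we write the proof for $j=1$. If $\delta=\delta(v)$ is zero, in particular if $m=0$, we take $\nu=v$. Otherwise we fix $z$ with $\delta_z=\delta$, so that $\sum b_i$ is maximal.

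Put $S=\theta_2+\dots+\theta_m$, so that $S+1\le2\theta_2$. Choose a rational number $\eta$ between $1/(500\theta_2^2)$ and $1/(400\theta_2^2)$, and put
$$\sigma=\delta/(p-1),\qquad r=w_1+\sigma,\qquad e=\eta\delta+2\sigma\le\delta/(200\theta_2^2).$$
Since $\theta_1\sigma\le\delta/\theta_1$, it is enough to find $\nu\ge v$ with
\begin{equation}\label{goal}
N(\nu)\le N(v)+\theta_1\sigma-\delta/(6\theta_2).
\end{equation}
By Lemma \ref{hasse} we have $v(f)\le r\ord f$ for all $f\ne0$. We distinguish three cases.

\medskip\noindent
(A) {\it Suppose that $r<49e$.} Take $\nu=r\cdot\ord$. Since $N(v)\ge\theta_1w_1+\delta-w_1$, we get
$$N(\nu)-N(v)\le\theta_1\sigma+(S+1)r-\delta\le\theta_1\sigma-\delta/2 .$$
From now on we assume that $r\ge49e$.

\medskip\noindent
(B) {\it Suppose that $v(f)\le(r-\eta\delta)\ord f$ for all $f\neq 0$.} Take $\nu=(x,u)$ with $u_i=\min(r-\eta\delta,\,b_i+\delta+\sigma)$. If $x^\alpha$ appears in $f$, write $\alpha=\alpha'+\alpha''$, where $\alpha''$ is the part on the indices with $u_i<r-\eta\delta$. Then $x^{\alpha'}$ appears in $D^{(\alpha'')}f$, so
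$$v(f)\le v(D^{(\alpha'')}f)+\langle u,\alpha''\rangle\le\langle u,\alpha\rangle .$$
Thus $\nu\ge v$. We have $N(\nu)\le N(v)+\theta_1\sigma-\theta_1\eta\delta+2S\delta$, and (\ref{goal}) follows from $\theta_1\eta\ge6\theta_2$.

\medskip\noindent
(C) {\it Suppose that $v(f)>(r-\eta\delta)l$ for some $f$ of order $l$.} We proceed in five steps.

\smallskip
{\it 1. A general projection.} Choose a basis $\epsilon_1,\dots,\epsilon_n$ of $\Lambda$ and elements $\pi_i$ of value $w_i$ such that the $\epsilon_i/\pi_i$ form a basis of $\Omega_v$. For $i\ge2$ replace $z_i$ by $z_i+c_ix_1$, with general $c_i$ in the infinite field $\kappa^p$. By maximality this does not change the $b_i$. Now $x_1^l$ appears in $f$, and $\epsilon_1,dz_2,\dots,dz_n$ is a basis of $\Lambda$.

With the new coefficient field put $R'=\kappa[[x_2,\dots,x_m]]$. Let $K'$ be its field of fractions and $v'$ the restriction of $v$, with weights $w'_2\ge\dots\ge w'_n$. The module $\bigoplus_{i\ge2}Vdz_i$ has a basis $\epsilon_i+g_i\epsilon_1$ with $g_i\in V$. Its saturation in $\Omega_v$ has the basis $(\epsilon_i+g_i\epsilon_1)/\pi_i$ and contains $\Omega_{v'}$. Hence $w'_i\le w_i$.

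\smallskip
{\it 2. A Weierstrass polynomial of degree less than $p$.} Take $M$ minimal with $Ml\ge(p-1)q$. Some component $g$ of $f^M$ contains the monomial $x_1^{p-1}$. For large $q$, Lemma \ref{cartier} gives
$$v(g)\ge(p-1)(r-\eta\delta)-\delta-lb_1/q\ge(p-1)(r-e)>0 .$$
So $g$ is a unit times a Weierstrass polynomial $h\in R'[x_1]$ of some degree $k$, and
\begin{equation}\label{h}
1\le k<p,\qquad v(h)\ge k(r-e).
\end{equation}

{\it 3. The induction hypothesis.} Take $M$ maximal with $Mk<2q$. Some component $g$ of $h^M$ contains the monomial $x_1$. Either $g$ is a unit or $g,x_2,\dots,x_m$ are coordinates, so $v(g)\le b_1$. Lemma \ref{cartier} gives $2qb_1\ge Mk(r-e)-q\delta$. Letting $q$ grow we obtain $w_1-b_1\le\delta/2+e$, whence $\sum_{i\ge2}(w_i-b_i)\ge\delta/3$.

By maximality, $\delta(v')=\sum_{i\ge2}(w'_i-b_i)$. Since $w'_i\le w_i$ and $\theta_i\ge1$, the induction hypothesis gives a rational center $\omega=(y,u')$ of $R'$, with $\omega\ge v'$ and $u'_2\ge\dots\ge u'_m$, such that
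\begin{equation}\label{ind}
\sum_{i\ge2}\theta_iu'_i\le\sum_{i\ge2}\theta_iw_i-\delta/(3\theta_2).
\end{equation}

{\it 4. The missing coordinate.} Extend $v$ and $\omega$ to algebraic closures $\bar K\supset\bar K'$ respectively, and let $\zeta_1,\dots,\zeta_k\in\bar K'$ be the roots of $h$. For a polynomial $F$ in one variable and $a\in\bar K$ put
$$v_a(F)=\min_j\,\bigl(v(D^{(j)}F(a))+jr\bigr),\qquad\rho_v(a,a')=\max(0,\,r-v(a-a')).$$
Define $\omega_a$ and $\rho_\omega$ in the same way. The functions $v_a$ and $\omega_a$ are valuations. By factoring $F$ into linear terms we get
\begin{equation}\label{lip}
|v_a(F)-v_{a'}(F)|\le\rho_v(a,a')\deg F,
\end{equation}
and the same holds for $\omega$.

Let $F\in R'[x_1]$. Lemma \ref{hasse} says that $v_{x_1}(F)=v(F)$. For $F=h$ this gives $\sum_i\rho_v(x_1,\zeta_i)=kr-v(h)\le ke$. The polynomial $\prod_iF(\zeta_i+W)$ has its coefficients in $R'$, where $\omega\ge v$. Therefore
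\begin{equation}\label{mean}
\frac1k\sum_i\omega_{\zeta_i}(F)\ \ge\ \frac1k\sum_iv_{\zeta_i}(F)\ \ge\ v(F)-e\deg F .
\end{equation}

Complete $y$ to an orthogonal $p$-basis $z'$ of $R'$ for $\omega$. Write $2q-1=Mk+j$ with $0\le j<k$. The component of $x_1^jh^M$ of index $(q-1,0,\dots,0)$, with respect to $(x_1,z')$, has the form $x_1-\phi$, with $\phi$ in the maximal ideal of $R'$.

The extension $K'(\zeta_i)/K'$ has degree less than $p$. So it is separable, its ramification index is prime to $p$, and its residue extension is separable. An orthogonal $p$-basis $s'$ of $K'$, made of a uniformizer and lifts of a residual $p$-basis, is then an orthogonal $p$-basis of $K'(\zeta_i)$. (If $\omega$ is trivial take $s'=z'$.) Consequently $(x_1-\zeta_i,s')$ is an orthogonal $p$-basis of $K'(\zeta_i)(x_1)$ for $\omega_{\zeta_i}$, and $\delta_{(x_1,z')}=r-\omega_{\zeta_i}(x_1)$. Lemma \ref{cartier} gives
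$$r-\rho_\omega(\zeta_i,\phi)=\omega_{\zeta_i}(x_1-\phi)\ge\frac Mq\,\omega_{\zeta_i}(h)-r .$$
By (\ref{h}) and (\ref{mean}) the mean of the $\omega_{\zeta_i}(h)$ is at least $k(r-2e)$. So for large $q$ the mean of the $\rho_\omega(\zeta_i,\phi)$ is at most $5e$. We fix such a $q$.

Let $\nu_0$ be the center with coordinates $x'=(x_1-\phi,y)$ and weights $(r,u')$. It is equal to $\omega_\phi$ on $R'[x_1]$. By (\ref{lip}) and (\ref{mean}),
\begin{equation}\label{six}
\nu_0(F)\ge v(F)-6e\deg F\qquad\mbox{for }F\in R'[x_1].
\end{equation}

{\it 5. Correction of the weights.} Put $\lambda=(r-e)/(r-7e)$. Given $0\ne g\in R$, take $M$ minimal with $Mk(r-e)\ge v(g)$, and divide: $g=Qh^M+F$ with $\deg F<Mk$. Then $v(F)\ge v(g)$. By (\ref{six}) we have $\nu_0(F)\ge v(g)/\lambda-6ek$ and $\nu_0(h^M)\ge Mk(r-7e)\ge v(g)/\lambda$. Applying this to the powers of $g$ we obtain $\lambda\nu_0\ge v$.

Let $\nu=(x',u)$ be obtained from $\lambda\nu_0$ by lowering to $r$ the weights which exceed $r$. We claim that $\nu\ge v$. Suppose that $x'^\alpha$ appears in $g\in\kappa[[x']]$, and let $\alpha''$ be the part of $\alpha$ on the lowered weights. The Hasse derivative $D$ of index $\alpha''$ with respect to $x'$ is an $R$-linear combination of the $D^{(\beta)}$ with $|\beta|\le|\alpha''|$. By Lemma \ref{hasse},
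$$v(g)\le v(Dg)+r|\alpha''|\le\lambda\nu_0(Dg)+r|\alpha''|\le\langle u,\alpha\rangle .$$
This proves the claim. We have $u_1=r\ge u_i$, and $u_i\le u'_i+(\lambda-1)r\le u'_i+7e$ for $i\ge2$. Since $7eS\le\delta/(6\theta_2)$, inequality (\ref{goal}) follows from (\ref{ind}). \fin

It follows that {\it a divisorial valuation with $v(I)\ge1$ satisfies $N(v)\ge\mu(I,R)$, and that it is a center if equality holds}. The same is true for $\mu_c$ if moreover $v(\m)\ge c$.

\subsection{Uniqueness and semicontinuity}

\begin{Lem}\label{hom}
Let $O=\kappa[[Y_1,\dots,Y_m]]$ be as in Theorem \ref{dom}, and give the $Y_i$ integer degrees. Let $I$ be generated by homogeneous elements and let $\omega$ be $c$-optimal. Put $\omega^h(f)=\min_j\omega(f_j)$, where the $f_j$ are the homogeneous parts of $f$. Then $\omega^h$ is a $c$-optimal center, and it has homogeneous coordinates.
\end{Lem}
\pf Extend $\omega$ to $\kappa(\xi)[[Y]]$, with the same coordinates and weights. Its restriction along the separable homomorphism $Y_i\mapsto\xi^{\deg Y_i}Y_i$ is $\omega^h$, as one checks modulo the powers of the maximal ideal. By Lemma \ref{resext} and Theorem \ref{dom}, $\omega^h$ is a $c$-optimal center. Its ideals contain the homogeneous parts of their elements. Take a homogeneous basis of $\m/\m^2$ adapted to the induced filtration, lift it in these ideals, and apply Lemma \ref{coord}. \fin

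\begin{Pro}\label{uniq}
Let $R$ be a complete suitable ring of characteristic $p$ and let $\nu$ be $c$-good. If $v$ is divisorial, with $v(I)\ge1$ and $v(\m)\ge c$, then $N(v)\ge N(\nu)$, with equality only if $v=\nu$. In particular there is exactly one $c$-good center.
\end{Pro}
\pf If $c=a/b>0$ we replace $I$ by $I^a+\m^b$ and divide the valuations by $a$. So let $c=0$. Form the ring $B$ of (\ref{rees}) for $\nu=(x,u)$. Let $O=\kappa[[X,t]]$ be its completion at the maximal homogeneous ideal. The homogeneous parts of $O$ are those of $B$.

We claim that every optimal center $\omega$ of $I'O$ satisfies $N(\omega)=N(\nu)$ and restricts to $\nu$ on $R=B_0$. We may replace $\omega$ by $\omega^h$. A homogeneous coordinate of degree $-1$ is a unit times $t$. So $\omega$ has homogeneous coordinates $(X',t)$, with some weights $(u',\rho)$. The $x'_i=t^{a_i}X'_i$ are coordinates of $R$, and $(x',u)=\nu$. Every exponent $\alpha$ of an element of $I$, with respect to $x'$, satisfies
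$$\langle u',\alpha\rangle+\rho\ell(\langle u,\alpha\rangle-1)\ge1 .$$
Hence $(x',u'')$ is admissible for $u''=(u'+\rho\ell u)/(1+\rho\ell)$. The weights $(u,0)$ are admissible for $I'$, so $N(u')\le N(\omega)\le N(u)$. By convexity $N(u'')\le N(u)$. Since $\nu$ is good we get $u''=u$. Then $u'=u$ and $\rho=0$, which proves the claim.

Extend $v$ to $R[t^{\pm1}]$ by $v(\sum f_jt^j)=\min v(f_j)$. This valuation is centered on a homogeneous prime of $B$, and $t$ has value zero. So it is divisorial for the local ring of $B$ at $(X,t)$, with the same non-zero weights as $v$. Extend it to $O$ by Lemma \ref{resext}. Theorem \ref{dom} and the claim give the result. \fin

\begin{Cor}\label{semi}
Let $O$ be a suitable ring of characteristic $p$, let $I$ be a proper ideal and let $O\to O'$ be separable. Then $\mu(I,O')\ge\mu(I,O)$. If $O'=O_\q$ and equality holds, then $\q$ contains every element of $O$ of positive value for the optimal center of $\hat O$.
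\end{Cor}
\pf Restrict a rational admissible center of $\hat O'$ to $O$, extend it to $\hat O$, and apply Proposition \ref{uniq}. For the last assertion start with an optimal center. \fin

\begin{Lem}\label{open}
Let $A$ be a regular domain, $I$ an ideal and $\q\supset I$ a prime with $A_\q$ suitable. There is a non-empty open subset of $V(\q)$ on which $\mu(I,A_\n)\ge\mu(I,A_\q)$ for all $\n$ of height $\le d$.
\end{Lem}
\pf After localizing, $A$ has a $p$-basis $z$ with $n$ elements. For a prime $\n\supset\q$ let $k_\n$ be an algebraic closure of its residue field. The Taylor expansion $z_i\mapsto z_i+Y_i$ defines a separable homomorphism $A_\n\to k_\n[[Y]]$, which maps coordinates to part of a system of coordinates. Put $m_c(\n)=\mu_c(I,k_\n[[Y]])$. Pulling back centers gives $\mu(I,A_\n)\ge m_c(\n)-cS_n$. Corollary \ref{semi} gives $m_c(\q)\ge\mu(I,A_\q)$.

For $c>0$, the number $m_c(\n)$ is determined by the list of the monomial ideals which contain $I$ modulo $(Y)^{\lceil1/c\rceil}$ after some change of coordinates. By Chevalley's theorem $m_c$ is a constructible function. Thus $\mu(I,A_\n)\ge\mu(I,A_\q)-cS_n$ on a non-empty open subset. For small $c$ the result follows from assertion 4 of Lemma \ref{basic}. \fin

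\section{Good centers in mixed characteristic}

In this section $R$ is any complete suitable ring and $I\subset\m$. A center is {\it vertical} if its support contains $p$. Then $\hat G$ has characteristic $p$. By Proposition \ref{uniq} and Lemma \ref{hom}, the ideal $J\hat G$ has exactly one $c$-good center, which is $c$-optimal and has homogeneous coordinates. A center with positive weights is vertical.

\begin{Lem}\label{star}
Let $\nu=(x,u)$ be rational with $\nu(I)\ge1$. There is $\varepsilon>0$ with the following property. Let $(x',u)=(x'',u)=\nu$, with initial forms $X'$ and $X''$, and let $u'$, $u''$ be positive rational vectors within $\varepsilon$ of $u$. Then:
\begin{enumerate}
\item $(x',u')$ is $c$-good for $I$ if and only if $(X',u')$ is $c$-good for $J\hat G$.
\item If $(X',u')=(X'',u'')$, then $(x',u')=(x'',u'')$.
\end{enumerate}
\end{Lem}
\pf The values of $\nu$ are discrete. So for small $\varepsilon$ and $\lambda\in\{1,u_1,\dots,u_m\}$, the inequality $\langle u,\alpha\rangle>\lambda$ implies $\langle u',\alpha\rangle>\lambda+\varepsilon$.

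Take $\lambda=1$. In the expansion of an element of $I$, only the terms of its class in degree $1$ of $G$ can have value $\le1$ for $(x',u')$. Hence the two centers in 1 are $c$-admissible together. In that case they have the same graded ring, a polynomial ring over $\kappa$, and the same initial ideal. We conclude by Lemma \ref{graded}.

Take $\lambda=u_i$. Under the hypothesis of 2, the value of $x''_i$ for $(x',u')$ is at least $u''_i$. We conclude by Lemma \ref{coord}. \fin

\begin{The}\label{mixed}
\begin{enumerate}
\item For $c>0$ there is exactly one $c$-good center $\nu_c$.
\item There is at most one vertical good center, and if it exists it is optimal.
\end{enumerate}
\end{The}
\pf 1. Let ${\cal K}(c)$ be the set of $c$-good centers. The set ${\cal K}(1)$ has one element, with all weights equal to $1$. Fix $c_1>0$. By Lemma \ref{basic} we can divide $[c_1,1]$ at finitely many rational points so that, on each open interval $\cal I$ obtained:
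\begin{itemize}
\item the functions $u_x(c)$ are affine, and any two of them agree everywhere or nowhere;
\item each form $\langle u,\alpha\rangle-u_i$ with $|\alpha|<1/c_1$ has constant sign along each of them.
\end{itemize}
By Lemma \ref{coord}, the equality $(x',u)=(x,u)$ means that $\langle u,\alpha\rangle\ge u_i$ for the exponents $\alpha$ of each $x'_i$. For $u=u_x(c)$ this condition does not depend on $c\in\cal I$. The center $(x,u_x(c))$ is $c$-good if and only if $u_{x'}(c)=u_x(c)$ for all these $x'$, and this does not depend on $c\in\cal I$ either. So the sets ${\cal K}(c)$, for $c\in\cal I$, are identified with one set ${\cal K}({\cal I})$ of families $c\mapsto(x,u_x(c))$.

Let $c_0$ be an end of $\cal I$. Each family has a well defined limit $\nu=(x,u_x(c_0))$. It suffices to show that this gives a bijection ${\cal K}({\cal I})\to{\cal K}(c_0)$. We apply Lemma \ref{star} to $\nu$, which is vertical.

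For $c$ near $c_0$ the center $(X,u_x(c))$ of $\hat G$ is $c$-good, hence $c$-optimal. The function $\mu_c(J,\hat G)$ is continuous, so $\nu_G$ is $c_0$-optimal. By Lemma \ref{graded} we get $\nu\in{\cal K}(c_0)$.

Two families with the same limit $\nu$ define the same center of $\hat G$ for $c$ near $c_0$, namely the $c$-good one. By Lemma \ref{star} they are equal.

Finally let $\nu=(x,u)\in{\cal K}(c_0)$. For each $c$ the $c$-optimal center of $\hat G$ has the form $(X',u_{X'}(c))$, with $X'$ homogeneous of degrees $u$. There are finitely many functions $u_{X'}$, so the same $X'$ serves for a sequence in $\cal I$ tending to $c_0$. Then $(X',u_{X'}(c_0))$ is $c_0$-optimal, so it is $\nu_G$ and $u_{X'}(c_0)=u$. By Lemma \ref{star}, lifts $x'$ of $X'$ define a family in ${\cal K}({\cal I})$ with limit $\nu$.

\smallskip
2. Let $\nu=(x,u)$ be vertical and good. For $c>0$ let $(X^c,u^c)$ be the $c$-optimal center of $\hat G$, with $X^c$ homogeneous of degrees $u$. Let $u^*$ be a limit point of $u^c$ as $c\to0$. By assertion 2 of Lemma \ref{basic} there is an admissible center $(X^*,u^*)$ with $\nu_G(X^*_i)\ge u_i$. It is optimal, since $\mu_c\to\mu$, so it is $\nu_G$. Hence $u^*\ge u$ and $N(u^*)=N(u)$. This shows that $u^c\to u$.

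By Lemma \ref{star} and assertion 1, for small $c$ we have $\nu_c=(x^c,u^c)$, where $x^c$ lifts $X^c$. Therefore $N(\nu)=\lim\mu_c(I,R)=\mu(I,R)$.

Moreover $\nu(f)=\lim\nu_c(f)$ for every $f\ne0$. Indeed, $\liminf\nu_c(f)\ge\nu(f)$ because $\nu=(x^c,u)$. In the other direction, $f$ has an exponent $\alpha$ with respect to $x^c$ such that $\langle u,\alpha\rangle=\nu(f)$ and $|\alpha|$ is the order in $\hat G$ of the initial form of $f$, which does not depend on $c$. So $\nu$ is determined by the $\nu_c$. \fin

\section{Embedded resolution procedure}

We first treat the singularities which lie over points of positive characteristic. Then we combine this with resolution in characteristic zero.

\subsection{The toric morphism of the optimal center}

Fix $1\le k\le d+1$. A homomorphism is {\it regular} if it is flat with geometrically regular fibers.

\begin{Pro}\label{local}
Let $R$ be a suitable ring. Let $I$ be an ideal which has rank $\ge k$ at every prime of residue characteristic zero, and suppose that $\mu=\mu(I,R)<S_k$.
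\begin{enumerate}
\item There is a unique optimal center $\nu$. It is vertical and it has coordinates in $R$.
\item If $R\to R'$ is a regular local homomorphism of suitable rings, the optimal center of $IR'$ is obtained from $\nu$ by adding coordinates of weight zero.
\item If a prime $\q$ contains the support $\p$ of $\nu$, then $\nu$ induces the optimal center of $R_\q$. Otherwise $\mu(I,R_\q)>\mu$.
\item Let $\n$ be a homogeneous prime of the ring $B$ of (\ref{rees}) which contains $t$ but not all the $X_i$ of positive weight. Then $\mu(I',B_\n)>\mu$.
\end{enumerate}
\end{Pro}
\pf The hypothesis on the rank passes to localizations, to regular extensions such as $\hat R$, and, for vertical centers, to $B$.

An optimal center of $\hat R$ induces an admissible center with $N<S_k$ at its support. It is therefore vertical by Lemma \ref{rank}, and unique by Theorem \ref{mixed}. We postpone the proof that it has coordinates in $R$.

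In assertion 2, let $\nu'$ be the center induced on $\hat R'$ and $G'$ its graded ring. The homomorphism $\hat G\to\hat G'$ is separable. By Corollary \ref{semi} the center $\nu'_{G'}$ is optimal. So $\nu'$ is good by Lemma \ref{graded}, and optimal by Theorem \ref{mixed}.

Suppose for the moment that $\nu$ has coordinates in $R$, for instance that $R$ is complete. The first part of 3 is proved in the same way, by localizing $G$ at the vertex over $\q$.

We prove 4 under the same assumption. The prime $\n$ is strictly contained in $(X,t)$, so $B_\n$ is suitable. We may suppose that $I'\subset\n$. The involution $t\mapsto-t$ preserves $I'$. It fixes the $X_i$, since the $a_i$ are even, so it is trivial modulo $t$. By Theorem \ref{mixed} it preserves the $c$-optimal center of $\hat B_\n$, for $c>0$. This center has thus coordinates which are eigenvectors, and one of them is a unit times $t$. Dropping it we obtain an admissible center for $J$ on the completion of $G_\n$. Letting $c\to0$ we get
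$$\mu(I',B_\n)\ge\mu(J,G_\n)>\mu .$$
The last inequality is Corollary \ref{semi} for the local ring of $G$ at the vertex.

We prove the second part of 3 for complete rings. By Lemma \ref{basic} we may use descending induction on $\mu$. So we may assume that
\begin{equation}\label{gen}
\mu(I_1,(R_1)_{\q_1})\ge\min(\mu(I_1,R_1),S_k)\quad\mbox{for all primes }\q_1
\end{equation}
whenever $R_1$ is suitable, $I_1$ satisfies the hypothesis on the rank, and $\mu(I_1,R_1)>\mu$. Indeed, if $\mu(I_1,R_1)\ge S_k$ this is Lemma \ref{rank}. Otherwise it follows from 3 for $\hat R_1$, because centers can be pulled back along regular homomorphisms.

Let $\q\not\supset\p$ and $\tilde\q=\q R[t^{\pm1}]\cap B$. The scheme ${\rm Proj}\bigoplus_{j\ge0}B_j$ is proper over $R$. So $\tilde\q$ is contained in a prime $\n$ as in 4, lying over $\m$. By (\ref{gen}) and 4,
$$\mu(I,R_\q)\ge\mu(I',B_{\tilde\q})\ge\min(\mu(I',B_\n),S_k)>\mu .$$

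It remains to descend $\nu$ from $\hat R$ to $R$; then 3 and 4 follow for $R$. Let $\hat\p$ be its support and $\p=\hat\p\cap R$. By 2 and 3 the invariant is equal to $\mu$ at $\hat\p$, hence at $\p$, hence at every minimal prime of $\p\hat R$. By 3 these minimal primes contain $\hat\p$. Since $\p\hat R$ is radical we get $\p\hat R=\hat\p$.

By 2, the optimal center at $\p$ induces the one at $\hat\p$, so it has positive weights. Its ideals are then extended from $\p$-primary ideals $\ga_\lambda\subset R$. The ideals $\ga_\lambda\hat R$ and $\ga_\lambda(\nu)$ are $\hat\p$-primary and agree at $\hat\p$, so they are equal. We choose elements of $\ga_{u_i}$ congruent modulo $\m^2$ to the coordinates of $\nu$, and we apply Lemma \ref{coord}. \fin

\subsection{The partial embedded resolution}

From now on in this section $X$ is a connected regular excellent Noetherian scheme of dimension $\le d$, whose residue fields of positive characteristic are $F$-finite of characteristic $>P(d)$.

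We recall the weighted blow-ups (see \cite{Wl} and \cite{ATW}). A {\it model} of $X$ is a regular scheme $\cal B$ with an action of a split torus $T$, defined inductively. The first model is $X\times\mathbf G_m$. Suppose given, on a model $\cal B$, ideals ${\cal A}_j$ which are locally generated by the monomials $x^\alpha$ with $\sum a_i\alpha_i\ge j$. Here the $a_i$ are positive integers, and the $x_i$ are homogeneous and form a regular sequence defining a regular subscheme. The {\it weighted blow-up} is the model
$${\cal B}'=\Spec\bigoplus_{j\in\Z}{\cal A}_jt^{-j}\ \setminus\ V\Bigl(\bigoplus_{j>0}{\cal A}_jt^{-j}\Bigr),\qquad T'=T\times\mathbf G_m .$$
Locally it is given by the toric morphism $x_i=t^{a_i}X_i$. The stack $[{\cal B}'/T']$ is the stack-theoretic weighted blow-up of $[{\cal B}/T]$.

Each model has a quotient $Y={\cal B}/T$. The morphism ${\cal B}\to Y$ is affine, and locally on $Y$ there are homogeneous units whose degrees span a subgroup of finite index. Indeed, the quotient of ${\cal B}'$ is ${\rm Proj}\bigoplus_{j\ge0}{\cal A}_j^T$, which is a blow-up of $Y$. Away from the images of the centers, $Y$ is $X$ and the action is free.

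An {\it invariant point} of $\cal B$ is the generic point of an irreducible invariant closed subset. By induction, as in Proposition \ref{local}, the local rings at invariant points have dimension $\le d$. Their residue fields are infinite. So they are suitable when the residue characteristic is positive. An invariant open condition holds everywhere if it holds at the invariant points.

\begin{Pro}\label{alg}
Let $I$ be an invariant ideal on a model, of rank $\ge k$ at all the points of characteristic zero. There is a finite sequence of weighted blow-ups after which the transform of $I$ has rank $\ge k$ everywhere. The integers $a_i$ are even, and the centers lie over the locus where $I$ does not have rank $\ge k$.
\end{Pro}
\pf For an invariant point $b$ put $\bar\mu(b)=\min(\mu(I,{\cal O}_b),S_k)$. By Lemma \ref{rank} and Proposition \ref{local} this function does not increase under specialization.

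We show that it is constant on a non-empty open subset of the closure of each $b$. If $\bar\mu(b)=S_k$ this follows from Lemma \ref{rank}. Otherwise the optimal center at $b$ extends to an affine neighborhood, on which it is admissible and has regular support. Its graded ring is a regular domain of characteristic $p$. It is $F$-finite, being excellent with $F$-finite field of fractions. By Lemmas \ref{open} and \ref{graded}, the center is good at the invariant points of a non-empty open subset of the closure of $b$. It is optimal there by Theorem \ref{mixed}.

By Noetherian induction $\bar\mu$ takes finitely many values, and its minimum is attained on a closed set $C$. Suppose that this minimum is less than $S_k$, and let $b\in C$ have optimal center $\nu$. Apply assertion 2 of Proposition \ref{local} to the action and to the projection $T\times{\cal B}\to\cal B$, at the generic point of $T\times b$. We find that $\nu(f)$ is the minimum of the values of the homogeneous parts of $f$. So $\nu$ has homogeneous coordinates.

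By assertion 3, the support of $\nu$ is $C$ near $b$. The ideals of $\nu$ are the primary ideals defined by the optimal center at the generic point of the component of $C$ through $b$. Hence they glue, and we can perform the weighted blow-up, with a common integer $\ell$ such that the $a_i$ are even.

The minimum of $\bar\mu$ increases strictly, by assertion 4 on the divisor $t=0$ and by assertion 2 elsewhere. By Lemma \ref{basic} it reaches $S_k$ in finitely many steps. \fin

\begin{Cor}\label{vert}
\begin{enumerate}
\item An invariant ideal which is trivial at the points of characteristic zero becomes invertible after weighted blow-ups over its zero set.
\item An invariant integral closed subscheme $Z$ which is regular at its points of characteristic zero has a regular strict transform after weighted blow-ups over ${\rm Sing}\,Z$.
\end{enumerate}
In both cases the $a_i$ are even.
\end{Cor}
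\pf For 1 take $k=d+1$; the last transform is the unit ideal. For 2 take for $k$ the codimension of $Z$. The strict transform has codimension $k$, and it is locally contained in a regular subscheme of codimension $k$. \fin

\subsection{The toric embedded resolution}

A blow-up is {\it supported} on a closed set if its ideal is trivial outside this set. A composition of blow-ups supported over a closed set is a blow-up supported on it (see \cite{Te1}, Lemma 2.1.4). We use two known results.

\smallskip\noindent
(I) On a regular quasi-excellent Noetherian $\Q$-scheme, finitely many blow-ups with regular centers lying over a given divisor make the support of its total transform a simple normal crossing divisor. Likewise, finitely many blow-ups with regular centers over the singular locus of a reduced closed subscheme make its strict transform regular (see \cite{Te2}, Theorems 1.1.3 and 1.1.9).

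\smallskip\noindent
(II) Let a split torus act on a regular scheme $\cal B$, with an affine quotient morphism ${\cal B}\to Y$. Let $E$ be a simple normal crossing divisor with invariant components. Suppose that over a dense open set $U\subset Y$ the action is free and $E$ is empty. Then there is a blow-up of $Y$, supported outside $U$, which is regular and on which the preimage of the image of $E$ is contained in a simple normal crossing divisor. Indeed, by \cite{AT}, Theorems 1.1.2 and 1.1.3, such a blow-up makes $Y$ toroidal, with this preimage in the boundary. A toroidal scheme is resolved by a blow-up supported on its boundary (see \cite{Ka} and \cite{Ni}).

\begin{The}\label{main}
Let $X$ be a regular excellent Noetherian scheme of dimension $\le d$. Suppose that its residue fields of positive characteristic are $F$-finite, of characteristic greater than $P(d)$.
\begin{enumerate}
\item Let $I$ be a nowhere zero ideal which is invertible at the points of characteristic zero, for instance the ideal of a divisor. After a finite sequence of weighted blow-ups over $V(I)$, its total transform is the ideal of a divisor with simple normal crossing support. The same holds on a regular scheme $X'$ which is a blow-up of $X$ supported on $V(I)$.
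\item Let $Z\subset X$ be an integral closed subscheme. After a finite sequence of weighted blow-ups over ${\rm Sing}\,Z$, its strict transform is regular. Some blow-up of $Z$ supported on ${\rm Sing}\,Z$ is regular.
\end{enumerate}
\end{The}
\pf We may assume that $X$ is connected. Any sequence of blow-ups of $X_\Q$ with regular connected centers can be followed on models. Suppose that ${\cal B}_\Q$ is a $T$-torsor over the current blow-up of $X_\Q$. Take the closure in $\cal B$ of the preimage of the next center. Make it regular by Corollary \ref{vert}, which does not change $[{\cal B}/T]_\Q$. Then blow it up with all $a_i=1$. We do this for the sequences given by (I).

In case 2 the strict transform of $Z$ is now regular at its points of characteristic zero. Corollary \ref{vert} makes it regular. Its quotient is a blow-up of $Z$ supported on ${\rm Sing}\,Z$, and we apply (II) to it with $E$ empty.

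In case 1 we make the total transform invertible, by applying Corollary \ref{vert} to its quotient by its divisorial part. Call an invariant prime divisor {\it reflective} if it is fixed pointwise by an element of order two of $T$. The exceptional divisors of a weighted blow-up with even $a_i$ are reflective, by means of $t\mapsto-t$. Strict transforms of reflective divisors are reflective.

Let $E$ be a component of the total transform which is not reflective. It is regular at its points of characteristic zero. Make it regular by Corollary \ref{vert}, and then blow it up with $a_1=2$. This preserves the simple normal crossings in characteristic zero, and it lowers the number of components which are not reflective. So we may assume that all the components are reflective.

Reflective divisors have simple normal crossings. At a common point, their involutions commute and act trivially on the residue field, so there are coordinates which are simultaneous eigenvectors. The fixed scheme of each involution is defined by its coordinates of eigenvalue $-1$. It contains a divisor, and it is not everything since the action is generically free. So each of the divisors is defined by one of these coordinates.

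The total transform is invertible and generated by invariant functions. Locally on the quotient $Y$ it is thus generated by one of them, and $I{\cal O}_Y$ is invertible. We conclude by (II). \fin

\section{Resolution of quasi-excellent schemes}

\subsection{Reduction to the embedded case}

For a point $x$ of characteristic $p$ of a scheme put $d(x)=\dim{\cal O}_x+\log_p[\kappa(x):\kappa(x)^p]$. On a scheme of finite type over $\Z$ this is at most the dimension. By the dimension inequality it does not increase when we pass to a point of a blow-up.

\begin{The}\label{qe}
Let $X$ be a reduced quasi-excellent Noetherian scheme of dimension $\le d$. Suppose that every point $x$ of characteristic $p>0$ satisfies $d(x)\le d$ and $p>P(4d+1)$. Then some blow-up of $X$ supported on ${\rm Sing}\,X$ is regular. For any nowhere dense closed subscheme $Z$ there is a regular blow-up, supported on $Z\cup{\rm Sing}\,X$, on which the preimage of $Z$ is a divisor with simple normal crossing support.
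\end{The}

The embedding dimension of $X$ is not bounded in terms of $d$, so we need a projection.

\begin{Lem}\label{proj}
Let $A$ be a complete local domain whose closed point $x$ has characteristic $p$ and satisfies $d(x)\le d$. Let $S$ be an integral blow-up of $\Spec A$ such that the complement $U$ of the closed fiber is regular. Then there is a complete regular local ring $A_0$ of dimension $\le d+1$, over which $A$ is finite, and a finite morphism $S\to\mathbf P^{3d}_{A_0}$ which is a closed immersion outside the closed fiber.
\end{Lem}
\pf Let $A_0$ be a power series ring over a Cohen ring of $\kappa(x)$, and map its variables to a system of parameters of $A$. For $y\in U$ over $s\in\Spec A_0$ we have
$$\dim\,\Omega_{U/A_0}\otimes\kappa(y)\le\dim{\cal O}_y+\dim\Omega_{\kappa(y)/\kappa(s)}\le d .$$
The first inequality holds because $U$ is regular. The second is the dimension inequality, together with the fact that in characteristic $p$ the degree of imperfection of $\kappa(s)$ is that of $\kappa(x)$ plus $\dim\overline{\{s\}}$.

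By prime avoidance some very ample sheaf $L$ on $S$ has $d+1$ sections without common zero. They define a finite morphism to a projective space $\mathbf P$ over $A_0$. It is a closed immersion outside the closed fiber if the schemes
$$(U\times_{\mathbf P}U)\setminus\mbox{diagonal}\qquad\mbox{and}\qquad\mathbf P(\Omega_{U/\mathbf P})$$
are empty. Both have dimension $\le2d-1$. Adding a section of $L$ replaces them by closed subschemes.

At each of their generic points, the sections which do not remove that point form the kernel of a non-zero $A_0$-linear map from $H^0(S,L)$ to a field. The maximal ideal of $A_0$ is not zero in these fields. Choose $a$ in this ideal and non-zero in all of them; its powers are then distinct in each. If $g_0,\dots,g_l$ generate $H^0(S,L)$, the section $\sum a^{jM}g_j$ avoids all the kernels for large $M$. So each new section lowers the dimension, and $2d$ of them suffice. \fin

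\noindent{\em Proof of Theorem \ref{qe}.} Let $X'\to X$ be a blow-up supported on ${\rm Sing}\,X$, and let $F$ be the closed image of ${\rm Sing}\,X'$. By Noetherian induction it suffices to make $F$ smaller if it is not empty. Let $x$ be a generic point of $F$ and put $S=X'\times_X\Spec\hat{\cal O}_x$. By quasi-excellence $S$ is reduced, and it is regular outside the closed fiber.

We claim that some blow-up of $S$ supported on the closed fiber is regular. If $x$ has characteristic zero this is proved in \cite{Te1}. Otherwise we first separate the components of $S$ by blowing up their intersections, and we may assume that $S$ is integral. Let $S_1$ be its image under the morphism of Lemma \ref{proj}. The ambient space has dimension $\le4d+1$. By Theorem \ref{main} some blow-up of $S_1$ supported on the closed fiber is regular. Being normal, it factors through the finite birational morphism $S\to S_1$. It is then the blow-up of $S$ along the inverse image of the same ideal. This proves the claim.

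The ideal of this blow-up contains a power of $\m_x$, so it comes from $X'\times_X\Spec{\cal O}_x$. Extend it to an ideal on $X'$ which is trivial outside the preimage of the closure of $x$, and blow it up. By faithful flatness the new set $F$ is contained in $F\setminus\{x\}$.

For the last assertion blow up $Z$, resolve the result, and apply the first part of Theorem \ref{main}. \fin

\subsection{An example}

Let $W$ be the ring of Witt vectors of $\bar{\mathbf F}_p$, with $p>P(3)$, and let
$$f=x^p+p^pz\in W[x,z].$$
The singular locus of $f=0$ is the line $x=p=0$. At the closed point $z=b^p$ of this line we have
$$f\equiv(x+bp)^p+p^p(z-b^p)\quad\mbox{modulo }(x,p)^{p+1}.$$
So the coordinates $(x+bp,\,p,\,z-b^p)$ with the weights $(\frac1p,\frac1{p+1},\frac1{p+1})$ form an admissible center. It is lexicographically smaller than every admissible center supported on the line. The lexicographic rule would therefore blow up each closed point separately.

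Consider instead the coordinates $(x,\,p,\,z-b^p)$ with the weights $(\frac1p,\frac1p,0)$. The initial ideal is generated by $X_1^p+zX_2^p$, where $X_1$ and $X_2$ are the initial forms of $x$ and $p$. In any homogeneous coordinates this form is $g_1X_1'^p+g_2X_2'^p$, where $g_1\partial_zg_2-g_2\partial_zg_1$ is a unit. Each $g_i$ has thus order at most one, and admissible weights satisfy $pu_i+u_3\ge1$ for $i=1,2$. It follows that
$$N(u)\ge\frac{\theta_1+\theta_2}p+\Bigl(\theta_3-\frac{\theta_1+\theta_2}p\Bigr)u_3 .$$
The coefficient of $u_3$ is positive, so this center is good. By Theorem \ref{mixed} it is optimal, at every closed point of the line. After the weighted blow-up the strict transform is $X_1^p+zX_2^p=0$. It is regular, since $X_2$ does not vanish on it.

\end{document}
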